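\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cW}{\mathcal{W}}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Fol}{Fol}
\newtheorem{theorem}{Theorem}
\renewcommand{\thetheorem}{\Alph{theorem}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{conv}[thm]{Convention}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{definition}[thm]{Definition}
\numberwithin{equation}{section}

\title[Counting and contracting elements]{Counting and contracting elements: Quasi-isometric embedding and translation length in every Cayley graph}
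\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let a finitely generated acylindrically hyperbolic group act on a metric space with two independent contracting elements. For every finite generating set, we prove that an exponentially generic $k$-tuple in a word ball generates a quasi-isometrically embedded free subgroup, and we obtain the optimal embedding constants. We also prove the law of large numbers with exponential bounds and the CLT for translation length in word balls. These results follow from a renewal structure for word geodesics, which also shows that every word metric on such a group has purely exponential growth.

\noindent{\bf MSC classes:} 20F67, 20F69, 57K20, 60F05
\end{abstract}

\maketitle

\section{Introduction}\label{section:intro}

This article concerns typical elements and typical subgroups of a group acting on a geodesic metric space $X$ with basepoint $o$. An isometry $g$ is \emph{contracting} if its orbit is a quasigeodesic onto which every disjoint ball has uniformly bounded projection. Its \emph{translation length} is $\tau(g):=\lim_{i} d(o,g^{i}o)/i$.

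Choi \cite{Cho22} studied random walks on groups with two independent contracting isometries. He proved exponential bounds and a central limit theorem (CLT) for the translation length, and showed that $k$ independent random walks generate a quasi-isometrically embedded subgroup with overwhelming probability. He transferred the last statement to word balls for specially constructed generating sets, most of whose elements come from a Schottky set. Our aim is to treat every generating set, and to prove for balls the sharp limit laws that are known for random walks.

\begin{conv}\label{conv:main}
Throughout, we assume that:
\begin{itemize}
\item $G$ is a finitely generated acylindrically hyperbolic group;
\item $G$ acts isometrically on a geodesic metric space $(X,d)$ with two independent contracting isometries, and
\item $S$ is an arbitrary finite symmetric generating set of $G$.
\end{itemize}
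We fix $o\in X$. We write $|g|$ for the word length, $B_{n}$ and $\Sigma_{n}$ for the ball and the sphere of radius $n$, and $\nu_{n}$ for the uniform probability measure on $B_{n}$.
\end{conv}

The first assumption concerns the abstract group only: the action on $X$ need not be proper, WPD or even faithful. It follows from the second assumption when one of the contracting isometries is WPD, for instance when the action is proper \cite{BBF15}. It cannot be omitted. Indeed, let $F_{2}\times F_{3}$ act on the Cayley tree of $F_{2}$. For the standard generators, a definite proportion of every ball acts trivially \cite[Example 1]{GTT18}.

Our main result is the following.

\begin{theorem}\label{thm:qi}
Let $(X,G,S)$ be as in Convention \ref{conv:main}. There exists $\lambda>0$ such that for each $0<\epsilon<\lambda$ there exists $K>0$ with the following property. For all $k,n\ge 1$, all but a proportion at most $Kk^{2}e^{-n/K}$ of the tuples $(g_{1},\ldots,g_{k})\in (B_{n})^{k}$ freely generate a subgroup $H$ such that $Ho$ is contracting, hence quasi-convex, and
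\[
(\lambda-\epsilon)\,nm\le d(o,wo)\le(\lambda+\epsilon)\,nm
\]
for every $m$ and every reduced word $w$ of length $m$ in $g_{1}^{\pm1},\ldots,g_{k}^{\pm1}$.
\end{theorem}

Compared with the counting theorem of \cite{Cho22}, the generating set is now arbitrary, the two embedding constants match, and $k$ may grow exponentially with $n$. Han and Yang \cite{HY} proved the genericity of quasi-isometrically embedded free subgroups in a different model, where one counts in the orbit metric of a statistically convex-cocompact action.

The case $k=1$ gives the counting version of the exponential bound in \cite{Cho22}, for the whole range of deviations. We also control the discrepancy between displacement and translation length. From now on, $\lambda$ is the constant of Theorem \ref{thm:qi}.

\begin{theorem}\label{thm:expBd}
Let $(X,G,S)$ be as in Convention \ref{conv:main}. For each $\epsilon>0$ there exists $K>0$ such that for all $n\ge1$ and $t\ge 0$,
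\begin{gather*}
\nu_{n}\big(\textrm{$g$ is contracting and $|\tau(g)-\lambda n|\le\epsilon n$}\big)\ge1-Ke^{-n/K},\\
\nu_{n}\big(d(o,go)-\tau(g)>t\big)\le Ke^{-t/K}.
\end{gather*}
\end{theorem}

For arbitrary generating sets, Choi proved the genericity of pseudo-Anosov mapping classes \cite{Cho24} and of WPD loxodromics \cite{Cho25}. The strongest previous result is due to Ding and Yang \cite{DY26a}. For actions with two independent contracting WPD elements, they proved that exponentially generic elements are contracting and satisfy $\tau(g)\ge(1-\epsilon)d(o,go)$ and $d(o,go)\ge c|g|$ for some $c>0$. Theorem \ref{thm:expBd} removes the WPD assumption on the action and shows that $\tau(g)/|g|$ concentrates at a single value. The next theorem describes the fluctuations.

\begin{theorem}[CLT]\label{thm:CLT}
Let $(X,G,S)$ be as in Convention \ref{conv:main}. There exists $\sigma\ge0$ such that, under $\nu_{n}$, both $\frac{1}{\sqrt n}(d(o,go)-\lambda n)$ and $\frac{1}{\sqrt n}(\tau(g)-\lambda n)$ converge in law to $\mathcal{N}(0,\sigma^{2})$. Moreover, $\sigma>0$ unless the orbit map $G\to X$ is a quasi-isometric embedding.
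\end{theorem}

Counting CLTs were proved by Calegari and Fujiwara for hyperbolic groups \cite{CF10}, and by Gekhtman, Taylor and Tiozzo for actions on hyperbolic spaces of groups with a suitable geodesic automaton \cite{GTT22}. Theorem \ref{thm:CLT} assumes no automaton. Theorems \ref{thm:qi}, \ref{thm:expBd} and \ref{thm:CLT} also hold for spheres.

As an example, take the mapping class group of a closed surface of genus at least $2$ with any finite generating set. Pseudo-Anosovs are contracting on Teichm\"uller space \cite{Min96}, and the orbit map is not a quasi-isometric embedding \cite{FLM01}. Hence the logarithm of the stretch factor satisfies a non-degenerate CLT in word balls. Using the curve complex instead, we see that exponentially generic $k$-tuples generate convex cocompact free subgroups.

All of this rests on a structure theorem for the word metric. Let $\omega:=\lim_{n}\frac1n\log\#\Sigma_{n}$. We call $E\subseteq G$ \emph{thin} if $\sum_{g\in E}e^{-s|g|}<\infty$ for some $s<\omega$.

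\begin{theorem}\label{thm:renewal}
Let $G$ be an acylindrically hyperbolic group with a finite symmetric generating set $S$. There exist a thin set $\cZ$ and finitely many triples $(\cA_{i},\cR_{i},\cB_{i})$ of thin sets such that:
\begin{enumerate}
\item $\sum_{r\in\cR_{i}}e^{-\omega|r|}=1$ for each $i$;
\item the map $(i;a,r_{1},\ldots,r_{k},b)\mapsto ar_{1}\cdots r_{k}b$, where $k\ge0$, $a\in\cA_{i}$, $r_{j}\in\cR_{i}$ and $b\in\cB_{i}$, is a bijection onto $G\setminus\cZ$, and
\item $|ar_{1}\cdots r_{k}b|=|a|+|r_{1}|+\cdots+|r_{k}|+|b|$ for each such product.
\end{enumerate}
Moreover, there exist $K>0$ and a periodic sequence $c_{n}\ge1$ such that
\[
\#\Sigma_{n}=\big(c_{n}+O(e^{-n/K})\big)e^{\omega n}.
\]
\end{theorem}

In particular, $G$ has \emph{purely exponential growth}: $\#B_{n}\asymp e^{\omega n}$. This was known for hyperbolic groups \cite{Coo93} and for Cayley graphs with a contracting element \cite{Yan19}. Choi asked whether it holds for mapping class groups and $\operatorname{Out}(F_{N})$, even for one generating set \cite[Question 1.7]{Cho25}, and the problem is left open in \cite{DY26a, DY26b}.

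Ding and Yang \cite{DY26a} showed that the number of conjugacy classes meeting $B_{n}$ is comparable to $\#B_{n}/n$, and that the conjugacy growth series is transcendental provided that the growth is purely exponential. Theorem \ref{thm:renewal} verifies this proviso. Together, the two results prove the transcendence conjecture of Antol\'in and Ciobanu \cite{AC17} for all finitely generated acylindrically hyperbolic groups.

\subsection{Structure of the paper}\label{subsection:structure}

Section \ref{section:prelim} collects the geometric lemmata. In Section \ref{section:growth} we prove purely exponential growth. The proof uses a differential inequality in the style of Aizenman and Newman \cite{AN84}, followed by a submultiplicativity argument of the kind used by Hutchcroft for self-avoiding walks \cite{Hut19}. Lemmata \ref{lem:backtrack} and \ref{lem:gap} are versions of the anchored length estimate and the growth gap of Ding and Yang \cite{DY26a}; we include short proofs for our setting.

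In Section \ref{section:renewal} we prove Theorem \ref{thm:renewal}. We combine Cannon's cone types \cite{Can84} with the cut point decompositions of Ornstein--Zernike theory \cite{CIV03}. In Section \ref{section:pattern} we show that every set of positive density contains every suitable pattern with the expected frequency. This replaces the pivoting technique of \cite{Gou22, Cho22}, and it lets us compare the different indices $i$ in Theorem \ref{thm:renewal}. Section \ref{section:limit} deduces Theorems \ref{thm:qi}, \ref{thm:expBd} and \ref{thm:CLT}. The reduction to random walks there follows the plan of \cite{CF10, GTT22}, and we use the CLT of Mathieu and Sisto \cite{MS20}.

\section{Preliminaries}\label{section:prelim}

The letters $C$, $K$ and $c$ denote positive constants whose values may change from line to line. We write $d_{S}$ for the word metric and $\Prob_{n}$ for the uniform probability measure on $\Sigma_{n}$.

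Fix an order on $S$, and order words first by their number of letters $\len(\cdot)$ and then lexicographically. Denote this order by $\prec$. The \emph{normal form} of $g\in G$ is the least word representing $g$. The set $\LL$ of normal forms is closed under taking subwords. We identify $G$ with $\LL$, and write $g[s,t]$ for the subword between positions $s$ and $t$. A word also stands for its value in $G$, and for the path that it spells in the Cayley graph.

\subsection{Contracting isometries and gates}\label{subsection:contracting}

We set $D(g):=d(o,go)$ and $L:=\max_{s\in S}D(s)$, so that $D(g)\le L|g|$. The Gromov product $(x,y)_{o}:=\frac12(d(o,x)+d(o,y)-d(x,y))$ is at most the distance from $o$ to any geodesic $[x,y]$. It does not increase when $x$ is moved towards $o$ along a geodesic.

\begin{definition}
A set $A\subseteq X$ is \emph{contracting} if the closest point projection $\pi_{A}(x)$ is nonempty for each $x\in X$, and $\diam(\pi_{A}(x)\cup\pi_{A}(y))$ is uniformly bounded over all $x,y$ with $d(x,y)\le d(x,A)$. An isometry $g$ is \emph{contracting} if $n\mapsto g^{n}o$ is a quasi-isometric embedding of $\Z$ with contracting image. Two contracting isometries $f,h$ are \emph{independent} if $(m,n)\mapsto d(f^{m}o,h^{n}o)$ is a proper function on $\Z^{2}$.
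\end{definition}

We use two standard properties of a contracting set $A$; see \cite{ACT15} or \cite[Section 2.2]{DY26a}.
\begin{itemize}
\item[(a)] There exists $K$ such that if $p\in\pi_{A}(x)$, $q\in\pi_{A}(y)$ and $d(p,q)>K$, then every geodesic $[x,y]$ passes within $K$ of both $p$ and $q$.
\item[(b)] For each $t$ there exists $t'$ such that every geodesic with endpoints within $t$ of $A$ stays within $t'$ of $A$.
\end{itemize}

\begin{definition}
A point $p\in X$ is a \emph{$C$-gate between $x$ and $y$} if every concatenation of at most five geodesics from $x$ to $y$ meets the closed ball $B_{X}(p,C)$.
\end{definition}

A point within $C'$ of a $C$-gate is a $(C+C')$-gate. The next lemma is our form of the Schottky sets of \cite{Gou22, Cho22}.

\begin{lem}\label{lem:Schottky}
For all $M,\ell\ge1$ there exist $C>0$, elements $u_{1},\ldots,u_{M}\in G$ and pairwise disjoint sets $X_{1},\ldots,X_{M}\subseteq X$ with the following property. If $x,y\notin X_{i}$, then $o$ is a $C$-gate between $x$ and $u_{i}y$, and $d(x,u_{i}y)\ge\ell$.
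\end{lem}

\begin{proof}
Let $f,h$ be independent contracting isometries with orbits $A=\langle f\rangle o$ and $A'=\langle h\rangle o$. Suppose that $p\in\pi_{A}(x)$ and $q\in\pi_{A'}(x)$ are both far from $o$. By (a), $[o,x]$ passes near $p$ and near $q$, say near $p$ first. By (b), $p$ is then near $A'$, and independence bounds $d(o,p)$. Hence there exists $K$, valid in (a), such that for each $x$ one of $\pi_{A}(x)$ and $\pi_{A'}(x)$ lies in $B_{X}(o,K)$.

Let $V:=\{x:\pi_{A}(x)\not\subseteq B_{X}(o,K)\}$. Choose $n$ such that $D(h^{j})>2K$ for $j\ge n$, and $D(f^{n})>7K+\ell$. Put $X_{i}:=h^{ni}V$ and $u_{i}:=h^{ni}f^{n}h^{-ni}$. Points of $X_{i}$ project to $A'$ within $K$ of $h^{ni}o$, so the $X_{i}$ are disjoint.

If $x,y\notin X_{i}$, then $h^{-ni}x$ and $h^{-ni}u_{i}y$ project to $A$ within $K$ of $o$ and of $f^{n}o$, respectively. By (a), their distance is at least $\ell$. Given a concatenation of at most five geodesics between them, choose a projection of each vertex. Two consecutive projections are more than $K$ apart, and the first such pair begins within $5K$ of $o$. By (a), the path meets $B_{X}(o,6K)$. Thus $h^{ni}o$ is a $6K$-gate between $x$ and $u_{i}y$.
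\end{proof}

\begin{lem}\label{lem:pingpong}
Let $g_{1},\ldots,g_{k}\in G$ and $C,t\ge0$. Suppose that $(ho,h'o)_{o}\le t$ for any two distinct letters $h,h'$ among the $2k$ letters $g_{i}^{\pm1}$. Suppose also that, for each $i$, a geodesic $[o,g_{i}o]$ contains a $C$-gate $p_{i}$ between its endpoints, at distance greater than $t+3C$ from both of them. Then
\[
D(h_{1}\cdots h_{m})\ge\sum_{j=1}^{m}\big(D(h_{j})-2t-2C\big)
\]
for every reduced word $h_{1}\cdots h_{m}$. Moreover, the $g_{i}$ freely generate a subgroup $H$ whose orbit map is a quasi-isometric embedding with contracting image.
\end{lem}

\begin{proof}
Put $p_{h}:=p_{i}$ for $h=g_{i}$ and $p_{h}:=g_{i}^{-1}p_{i}$ for $h=g_{i}^{-1}$. Let $U_{h}:=B_{X}(p_{h},C)$, so that $hU_{h^{-1}}=U_{h}$. For $h\ne h'$ we have $(p_{h},p_{h'})_{o}\le t$. A geodesic issuing from $o$ cannot meet both $U_{h}$ and $U_{h'}$, because the two meeting points would have Gromov product greater than $t+2C$.

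We claim that if a reduced word $w$ begins with $h$, then every geodesic $[o,wo]$ meets $U_{h}$, and hence misses the other balls. Write $w=hw'$. By induction $[o,w'o]$ misses $U_{h^{-1}}$, so $[ho,wo]$ misses $U_{h}$. The claim follows from the gate property for the path $o\to wo\to ho$.

Let $w=h_{1}\cdots h_{m}$, $w_{j}:=h_{1}\cdots h_{j}$, $q_{j}:=w_{j-1}p_{h_{j}}$ and $q_{m+1}:=wo$. By the claim, the geodesics $[w_{j-1}o,o]$, $[wo,w_{j}o]$ and $[q_{j+1},w_{j}o]$ miss $B_{X}(q_{j},C)$. For the last one we take a subsegment of $w_{j}[o,h_{j+1}o]$, or a point if $j=m$. Hence $[o,q_{j+1}]$ meets this ball, and
\[
d(o,q_{j+1})\ge d(o,q_{j})+d(q_{j},q_{j+1})-2C.
\]
For $j<m$ we also have $d(q_{j},q_{j+1})\ge d(o,p_{h_{j}^{-1}})+d(o,p_{h_{j+1}})-2t$. Since $d(o,p_{h})+d(o,p_{h^{-1}})=D(h)$, summing gives the asserted inequality. Its summands are positive, so $H$ is free and quasi-isometrically embedded. In particular, closest points in $A:=Ho$ exist.

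Let $d(x,y)\le d(x,A)$. After a translation, given projections of $x$ and $y$ are $o$ and $wo$. Suppose that $w$ is long, and let $j=\lfloor m/2\rfloor$. The ball $U:=B_{X}(q_{j},C)$ lies within $C':=C+\max_{i}D(g_{i})$ of $w_{j-1}o$, and $w_{j-1}o$ is more than $4C'$ away from $o$ and from $wo$. Every point of $[x,o]$ has $o$ as a closest point in $A$, so $[x,o]$ misses $U$. Likewise $[y,wo]$ misses $U$. Applying the gate property to
\[
w_{j-1}o\to o\to x\to y\to wo\to w_{j}o,
\]
we find $q\in[x,y]\cap U$. Then $d(x,y)\le d(x,A)\le d(x,q)+C'$, so $d(q,y)\le C'$. This gives $d(y,w_{j-1}o)\le2C'$ and $d(wo,w_{j-1}o)\le4C'$, a contradiction. Hence $m$ is bounded and $A$ is contracting.
\end{proof}

\subsection{An auxiliary quasi-tree}\label{subsection:tree}

An action on a space $Y$ is \emph{acylindrical} if for each $r$ there exist $r',n$ such that, for any two points at distance at least $r'$, at most $n$ group elements move both of them by at most $r$. Balasubramanya \cite{Bal17} proved that every acylindrically hyperbolic group has a non-elementary acylindrical action on a quasi-tree $Y$. Kerr \cite{Ker23} proved that every quasi-tree is $(1,C)$-quasi-isometric to an $\mathbb{R}$-tree $T$.

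Fix $y_{0}\in Y$ and put $\|g\|:=d_{Y}(y_{0},gy_{0})$. After rescaling $Y$ and $T$, we have $\|g\|\le|g|$, and we have a map $\theta:G\to T$, not necessarily equivariant, with
\[
\big|d_{T}(\theta g,\theta h)-\|g^{-1}h\|\big|\le1,\qquad d_{T}(\theta g,\theta h)\le d_{S}(g,h).
\]
Let $x_{0},\ldots,x_{n}$ be a path in the Cayley graph. Each $z\in[\theta x_{0},\theta x_{n}]$ lies in some $[\theta x_{i},\theta x_{i+1}]$. We call the least such $i$ the \emph{passage time} and $x_{i}$ the \emph{passage vertex} of $z$. Then $d_{T}(\theta x_{i},z)\le1$, and the passage time is nondecreasing along $[\theta x_{0},\theta x_{n}]$.

\begin{lem}\label{lem:separation}
There exist $\Delta>0$ and a function $R(\cdot)$ with the following property. Let $d_{T}(z,z')\ge\Delta$, let $\theta g,\theta h$ be within $1$ of $z$, and let $\theta g',\theta h'$ be within $1$ of $z'$. If $d_{S}(g,g')\le M$ and $d_{S}(h,h')\le M$, then $d_{S}(g,h)\le R(M)$.
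\end{lem}

\begin{proof}
Put $u=g^{-1}g'$, $v=h^{-1}h'$ and $k=g^{-1}h$. Then $\|u\|\ge\Delta-3$, $\|k\|\le3$ and $\|u^{-1}kv\|\le3$. If $k_{1}$ also satisfies the last two inequalities, then $k_{1}k^{-1}$ moves $y_{0}$ and $uy_{0}$ by at most $6$. For large $\Delta$, acylindricity leaves finitely many $k$ for each of the finitely many pairs $u,v\in B_{M}$.
\end{proof}

The following is a form of the extension lemma \cite{Yan19}, together with a bound on multiplicities.

\begin{lem}\label{lem:glue}
There exist a finite set $F\subseteq G$, a constant $C$, and for all $a,b\in G$ an element $a*b\in aFb$, such that $\|a*b\|\ge\|a\|+\|b\|-C$ and
\[
\#\{(a,b):a*b=g\}\le C(\|g\|+1)\quad\textrm{for each }g\in G.
\]
\end{lem}

\begin{proof}
Take three independent loxodromics $\varphi_{1},\varphi_{2},\varphi_{3}$ of $Y$, and let $F=\{\varphi_{1}^{m},\varphi_{2}^{m},\varphi_{3}^{m}\}$ with $m$ large. The constants $c_{1},c_{2},c_{3}$ below do not depend on $m$. By hyperbolicity, at most one $f\in F$ has $(a^{-1}y_{0},fy_{0})_{y_{0}}>c_{1}$, and at most one has $(f^{-1}y_{0},by_{0})_{y_{0}}>c_{1}$. Choose another $f$ and set $a*b:=afb=:g$.

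The broken geodesic through $\theta(id),\theta a,\theta(af),\theta g$ has bounded overlaps at its two corners, and its middle segment is long. So $\theta a$ and $\theta(af)$ lie within $c_{2}$ of the points of $[\theta(id),\theta g]$ at distances $\|a\|$ and $\|a\|+\|f\|$ from $\theta(id)$ (or of its endpoint), and $\|g\|\ge\|a\|+\|f\|+\|b\|-c_{2}$.

Suppose that $a'*b'=g$ with the same $f$, and that $\big|\|a\|-\|a'\|\big|\le1$. Then $a'a^{-1}$ moves $ay_{0}$ and $afy_{0}$ by at most $c_{3}$. For large $m$, acylindricity bounds the number of such $a'$. Since $\|a\|\le\|g\|+c_{2}$, and $(a,f,g)$ determines $b$, the bound follows.
\end{proof}

\begin{lem}[cf. {\cite{DY26a}}]\label{lem:backtrack}
For each $v>0$ there exists $C_{v}$ such that, whenever $g=g_{1}\cdots g_{m}$ and $|g|=\sum_{j}|g_{j}|$, we have
\[
\sum_{j=1}^{m}\|g_{j}\|\le\|g\|+v|g|+C_{v}m.
\]
\end{lem}

\begin{proof}
Let $\gamma_{1},\ldots,\gamma_{m}$ be consecutive subpaths of a word geodesic $\gamma$ that spell $g_{1},\ldots,g_{m}$. Let $I_{j}$ and $I$ be the segments of $T$ joining the images of the endpoints of $\gamma_{j}$ and of $\gamma$. Root $T$ at $\theta(id)$, and let $z^{-}$ be the point at distance $\Delta$ from $z$ towards the root, when it exists. Fix $M\ge4\Delta/v$. Let $F_{j}$ be the set of $z\in I_{j}$ such that:
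\begin{itemize}
\item $z^{-}\in I_{j}$;
\item the passage times of $\gamma_{j}$ at $z$ and $z^{-}$ differ by at most $M$, and
\item $z$ is more than $R(M)+1$ away from the endpoints of $I_{j}$.
\end{itemize}
If $z\in F_{j}\cap F_{j'}$ with $j\ne j'$, then by Lemma \ref{lem:separation} its passage vertices on $\gamma_{j}$ and $\gamma_{j'}$ are within $R(M)$ of each other. Since $\gamma$ is geodesic, the first one is then within $R(M)$ of an endpoint of $\gamma_{j}$, contrary to the third condition. So the sets $F_{j}$ are disjoint.

Write $|\cdot|_{T}$ for length measure. Parametrize $I_{j}$ by arclength, with passage time $t(\cdot)$. Monotonicity gives $\int(t(x+\Delta)-t(x))\,dx\le\Delta|g_{j}|$. By Markov's inequality,
\[
|I_{j}\setminus F_{j}|_{T}\le2\Delta+2\Delta|g_{j}|/M+2R(M)+2.
\]
As $T$ is a tree, $I_{j}\subseteq I\cup\bigcup_{j'\ne j}I_{j'}$. Hence $\bigcup_{j}F_{j}\subseteq I\cup\bigcup_{j}(I_{j}\setminus F_{j})$, and so $\sum_{j}|I_{j}|_{T}\le|I|_{T}+2\sum_{j}|I_{j}\setminus F_{j}|_{T}$. The lemma follows.
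\end{proof}

We say that a word, not necessarily geodesic, is \emph{$K$-escaping} if each of its prefixes $v$ satisfies $\len(v)\le K(\|v\|+1)$.

\begin{lem}\label{lem:track}
For each $K$ there exists $R$ with the following property. Let $a,b$ be words such that $a^{-1}$ and $b$ are $K$-escaping and $\|ab\|\ge\|a\|+\|b\|-K$. Then:
\begin{enumerate}
\item $\|a'b'\|\ge\|a'\|+\|b'\|-R$ for each suffix $a'$ of $a$ and each prefix $b'$ of $b$;
\item every path from $id$ to $ab$ of length at most $|ab|+K$ passes within $R$ of $a$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $J$ be the common part of the segments from $\theta a$ to $\theta(aa'^{-1})$ and to $\theta(ab')$. We must bound its length, and may assume that it exceeds $K+2$. The segments from $\theta a$ to $\theta(id)$ and to $\theta(ab)$ share a length of at most $K+2$. So one of them, say the second, leaves $J$ within $K+2$ of $\theta a$. Then $[\theta(ab'),\theta(ab)]$ passes within $K+2$ of $\theta a$, and some prefix $b''$ of $b$ extending $b'$ has $\|b''\|\le K+4$. Thus $|J|_{T}\le\len(b'')\le K(K+5)$.

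(2) Let $I=[\theta(id),\theta(ab)]$. If $|I|_{T}<\Delta$, then $\len(a)$ is bounded and we are done. Otherwise subdivide $I$ by points $z_{0},\ldots,z_{q}$ with gaps in $[\Delta,2\Delta]$. Let $g_{i}$ and $h_{i}$ be the passage vertices of $z_{i}$ on the path spelled by $ab$ and on the given path, except that $g_{q}=h_{q}$ is the last vertex. Some $z_{i_{0}}$ is within $K+2+\Delta$ of $\theta a$. By the escaping property, $g_{i}$ is at most $C(|i-i_{0}|+1)$ steps from $a$ along the first path, where $C=C(K)$.

Put $M=3C$, and call $i$ \emph{close} if $d_{S}(g_{i},h_{i})\le R(M)$. The indices $0$ and $q$ are close. If $i$ is not close, then by Lemma \ref{lem:separation} one of the two paths takes more than $M$ steps between its $i$-th and $(i+1)$-th marked vertices. Let $i\le i_{0}\le j$ be the close indices nearest to $i_{0}$. The first path takes at most $C(j-i+2)$ steps from $g_{i}$ to $g_{j}$. The second takes at most $d_{S}(h_{i},h_{j})+K$ steps from $h_{i}$ to $h_{j}$. Therefore
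\[
3C(j-i-1)\le2C(j-i+2)+2R(M)+K.
\]
This bounds $j-i$, and hence $d_{S}(h_{j},a)$.
\end{proof}

\section{Growth estimates}\label{section:growth}

Since $G$ contains a free subgroup of rank two, $\omega>0$. Let $\cP(s):=\sum_{g\in G}e^{-s|g|}$.

\begin{prop}\label{prop:pure}
There exists $C_{0}$ such that $e^{\omega n}\le\#\Sigma_{n}\le\#B_{n}\le C_{0}e^{\omega n}$ for all $n$.
\end{prop}

\begin{proof}
The sequence $a_{n}:=e^{-\omega n}\#\Sigma_{n}$ is submultiplicative, so $a_{n}\ge1$ by Fekete's lemma. In particular, $\cP(s)\to\infty$ as $s\downarrow\omega$. Since $|a*b|\le|a|+|b|+C$ and $\|g\|\le|g|$, Lemma \ref{lem:glue} gives
\[
\cP(s)^{2}\le C\sum_{g\in G}(|g|+1)e^{-s|g|}=C\big(\cP(s)-\cP'(s)\big)\qquad(\omega<s\le\omega+1).
\]
For $s$ close to $\omega$ we have $\cP(s)\ge2C$, and hence $(1/\cP)'(s)\ge1/2C$. Integrating, we obtain $\cP(s)\le2C/(s-\omega)$ for such $s$. Therefore, for large $n$,
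\[
\sum_{k=0}^{n}a_{k}\le e\,\cP(\omega+1/n)\le2eCn.
\]
Finally, $\sqrt{a_{n}}\le\sqrt{a_{k}a_{n-k}}\le\frac12(a_{k}+a_{n-k})$ for each $0\le k\le n$. Averaging over $k$ gives $\sqrt{a_{n}}\le2eC$. Summing over spheres gives the bound for balls.
\end{proof}

We will use the following immediate consequence repeatedly.

\begin{cor}\label{cor:product}
Cut $g\in\Sigma_{n}$ into $m$ consecutive subwords of prescribed lengths $n_{1},\ldots,n_{m}$. Under $\Prob_{n}$, their joint law is at most $C_{0}^{m}\,\Prob_{n_{1}}\times\cdots\times\Prob_{n_{m}}$.
\end{cor}

\begin{lem}[cf. {\cite{DY26a}}]\label{lem:gap}
There exist $\epsilon_{0}\in(0,1)$ and $\kappa,C>0$ such that for all $n$,
\[
\#\{g\in\Sigma_{n}:\|g\|\le\epsilon_{0}n\}\le Ce^{(\omega-\kappa)n}.
\]
\end{lem}

\begin{proof}
Let $\epsilon>0$ and $E_{N}:=\{g\in\Sigma_{N}:\|g\|\le4\epsilon N\}$. Each $g\in E_{N}$ can be cut as $ab$ in $N+1$ ways. When $N$ is large, Lemma \ref{lem:backtrack} gives $\|a*b\|+1\le6\epsilon N$ for all of them. By Lemma \ref{lem:glue}, we get $(N+1)\#E_{N}\le6C\epsilon N\cdot\#B_{N+C}$. Hence $\Prob_{N}(E_{N})\le C_{1}\epsilon$, where $C_{1}$ does not depend on $\epsilon$.

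Fix $\epsilon$ with $2C_{0}\sqrt{C_{1}\epsilon}\le1/2$. Take $N$ large enough for the above, and such that $C_{\epsilon/2}\le\epsilon N/4$. Cut $g\in\Sigma_{n}$ into $m=\lfloor n/N\rfloor$ blocks of length $N$ and a remainder. If $\|g\|\le\epsilon n$ and $m$ is large, then by Lemma \ref{lem:backtrack} the norms of the blocks sum to at most $2\epsilon mN$. So at least half of the blocks lie in $E_{N}$. By Corollary \ref{cor:product}, this has probability at most $C_{0}^{m+1}2^{m}(C_{1}\epsilon)^{m/2}\le C_{0}2^{-m}$.
\end{proof}

\section{The renewal structure}\label{section:renewal}

\subsection{Cut points}

In this section we put $\epsilon:=\epsilon_{0}/2$. We also fix an integer $N$, large enough for Lemmata \ref{lem:align} and \ref{lem:massGap} below.

\begin{definition}\label{dfn:cut}
A word $b\in\LL$ is \emph{forward} if each prefix of length $jN$, $j\ge1$, has norm at least $\epsilon N(j+1)$. A word $a\in\LL$ is \emph{backward} if $N$ divides $|a|$ and each suffix of length $jN$, $j\ge1$, has norm at least $\epsilon N(j+1)$. A position $t$ is a \emph{cut point} of $w\in\LL$ if $w[0,t]$ is backward and $w[t,|w|]$ is forward.
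\end{definition}

A prefix of length $k$ of a forward word has norm at least $\epsilon k-N$, and so does a suffix of length $k$ of a backward word. Thus forward words and inverses of backward words are $(N/\epsilon)$-escaping.

\begin{lem}\label{lem:align}
Let $a$ be backward, let $b$ be forward, and suppose that the concatenation $ab$ lies in $\LL$. Then $\|ab\|\ge\|a\|+\|b\|-\epsilon N$. If $a$ is also forward, then $ab$ is forward. If $b$ is also backward, then $ab$ is backward.
\end{lem}

\begin{proof}
Let $[\theta a,z]$ be the common part of $[\theta a,\theta(id)]$ and $[\theta a,\theta(ab)]$, and let $h$ be its length. The path $ab$ has vertices $x$ before $a$ and $x'$ after $a$ whose images are within $1$ of $z$. Each of them is at most $(h+2+N)/\epsilon$ steps from $a$. Apply Lemma \ref{lem:backtrack} with $v=\epsilon^{2}/10$ to the subword from $x$ to $x'$, cut at $a$. We get
\[
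2(h-2)\le3+\epsilon(h+2+N)/5+2C_{v}.
\]
For large $N$ this yields $2h+3\le\epsilon N$, which proves the inequality.

Suppose that $a$ is forward of length $iN>0$, and let $b'$ be a prefix of $b$ of length $jN>0$. The inequality applied to $ab'$ gives
\[
\|ab'\|\ge\epsilon N(i+1)+\epsilon N(j+1)-\epsilon N=\epsilon N(i+j+1).
\]
So $ab$ is forward. The last assertion is symmetric.
\end{proof}

Let $t$ be a cut point of $w$, and let $s\le t$. If $s$ is a cut point of $w$, then it is one of $w[0,t]$. Conversely, if $s$ is a cut point of $w[0,t]$, then $w[s,t]$ is forward and backward. By Lemma \ref{lem:align}, $w[s,|w|]$ is forward, so $s$ is a cut point of $w$. The same holds on the right of $t$. Thus \emph{the cut points of $w$ are exactly those of its two pieces}.

Call $w\in\LL$ \emph{initial} if its only cut point is $|w|$, and \emph{terminal} if its only cut point is $0$. Call it \emph{irreducible} if it is nonempty and its cut points are exactly $0$ and $|w|$. Every $w\in\LL$ with a cut point factors as
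\begin{equation}\label{eqn:factor}
w=a\,d_{1}\cdots d_{k}\,b\qquad(\textrm{$a$ initial, $d_{j}$ irreducible, $b$ terminal}).
\end{equation}
Conversely, suppose that such a concatenation lies in $\LL$. By Lemma \ref{lem:align} and induction, its junctions are cut points, and so they are all of its cut points. Hence the factorization is unique.

\begin{lem}\label{lem:massGap}
The words $w\in\LL$ for which at least half of the multiples of $N$ in $(0,|w|)$ are not cut points form a thin set. In particular, the initial words, the irreducible words, the terminal words and the words without cut points form thin sets.
\end{lem}

\begin{proof}
Let $|w|=n$, and let $m$ be the number of multiples of $N$ in $(0,n)$. Each one that is not a cut point is an endpoint of an interval $[s,t]$ with $s,t\in N\Z$, $s<t$ and $\|w[s,t]\|\le\epsilon_{0}(t-s)$. Pass to a minimal subfamily of these intervals with the same union, and take either the odd-numbered or the even-numbered ones. We obtain disjoint intervals containing at least $m/4$ multiples of $N$. Their total length is at least $mN/8$.

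There are at most $3^{m+2}$ such families. For each family, cut $w$ at the endpoints of its intervals. By Proposition \ref{prop:pure} and Lemma \ref{lem:gap}, there are at most $C^{m+1}e^{\omega n-\kappa mN/8}$ possible words, where $C$ does not depend on $N$. It suffices to take $N$ with $3Ce^{-\kappa N/8}<1$.
\end{proof}

\subsection{Finitely many states}

For a backward word $a$, let
\[
\Fol(a):=\{b:\textrm{$b$ is forward and the concatenation $ab$ lies in $\LL$}\}.
\]
We call these sets \emph{states}.

\begin{lem}\label{lem:finite}
There are finitely many states.
\end{lem}

\begin{proof}
Let $R$ be given by Lemma \ref{lem:track} for $K=N/\epsilon$. The \emph{type} of $a$ records, for each $x\in B_{2R+2}$, the integer $|ax|-|a|$ and whether the normal form of $ax$ precedes $a$. There are finitely many types. We show that backward words $a,a'$ of the same type have the same state.

Otherwise, up to exchanging them, there is a shortest $b\in\Fol(a)\setminus\Fol(a')$. Write $b=b_{0}s$ with $s\in S$. Then $a'b_{0}\in\LL$. Let $w\prec a'b$ be the normal form of the element $a'b$. The word $ws^{-1}$ spells a path from $id$ to $a'b_{0}$ of length at most $|a'b_{0}|+2$. By Lemmata \ref{lem:align} and \ref{lem:track}, the geodesic $w$ passes within $R+1$ of $a'$, and it does so at a time within $R+1$ of $|a'|$. Write $w=w'w''$ with $|w'|=\min(|a'|,|w|)$. Then $w'$ represents $a'x$ for some $x\in B_{2R+2}$, and $w''$ represents $x^{-1}b$.

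Let $v$ be the normal form of $ax$. The word $vw''$ represents $ab$, and $|v|-|a|=|w'|-|a'|$. If $|w|<|a'|+|b|$, then $vw''$ is shorter than $ab$. If $|w|=|a'|+|b|$, then $|w'|=|a'|$. Moreover $w'\ne a'$, since otherwise $w''$ and $b$ would be normal forms of the same element. So $w'\prec a'$, and the equality of types gives $v\prec a$ with $|v|=|a|$. In both cases $vw''\prec ab$, which contradicts $ab\in\LL$.
\end{proof}

Let $q=\Fol(a)$ and let $d\in q$ be irreducible. By Lemma \ref{lem:align}, $ad$ is backward and
\[
\Fol(ad)=\{b:\textrm{$b$ is forward and $db\in q$}\}.
\]
This depends only on $q$ and $d$. Form a directed graph on the states, with an edge labelled $d$ from $q$ to $\Fol(ad)$ for each irreducible $d\in q$. By \eqref{eqn:factor}, the words of $\LL$ with a cut point correspond bijectively to the following data: an initial word $a$, a path starting at $\Fol(a)$, and a terminal word belonging to the last state of the path.

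\begin{proof}[Proof of Theorem \ref{thm:renewal}]
Call a set $\cW$ of states \emph{negligible} if the labels of the paths that visit only $\cW$ form a thin set. The empty set is negligible. Fix a maximal negligible set $\cW$.

For a state $q\notin\cW$, let $\cR_{q}$ be the set of labels of nonempty loops at $q$ whose intermediate states lie in $\cW$. It is thin by Lemma \ref{lem:massGap}, so $R_{q}(s):=\sum_{r\in\cR_{q}}e^{-s|r|}$ is analytic near $\omega$. If $R_{q}(\omega)<1$, then $R_{q}(s)<1$ for some $s<\omega$, and $\cW\cup\{q\}$ is negligible. So $R_{q}(\omega)\ge1$. On the other hand, fix $a$ with $\Fol(a)=q$. The words $ar_{1}\cdots r_{k}$ with $r_{j}\in\cR_{q}$ are distinct elements of $\LL$. Hence $\sum_{k}R_{q}(s)^{k}<\infty$ for all $s>\omega$. We conclude that $R_{q}(\omega)=1$, and so $1-R_{q}(s)\le C(s-\omega)$.

No path visits two distinct states outside $\cW$. Otherwise some path with label $v$ joins distinct states $q,q'\notin\cW$ with all intermediate states in $\cW$. The words $ar_{1}\cdots r_{k}vr_{1}'\cdots r_{l}'$, with $r_{j}\in\cR_{q}$ and $r_{j}'\in\cR_{q'}$, are then distinct elements of $\LL$. This gives $\cP(s)\ge c(s-\omega)^{-2}$ near $\omega$, contrary to Proposition \ref{prop:pure}.

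We take the states $q\notin\cW$ as the indices $i$. Let $\cZ$ consist of the words without cut points and the words whose path stays in $\cW$. Let $\cA_{q}$ consist of the words $ad_{1}\cdots d_{k}$ whose path ends at $q$ and stays in $\cW$ before that. Let $\cB_{q}$ consist of the words $d_{1}\cdots d_{k}b$ read from $q$ whose path stays in $\cW$ after its starting point. These sets are thin, and (1), (2), (3) hold.

In terms of the growth series of these sets, we have
\[
\sum_{n}\#\Sigma_{n}z^{n}=\cZ(z)+\sum_{i}\frac{\cA_{i}(z)\cB_{i}(z)}{1-\cR_{i}(z)}.
\]
Each series on the right converges in a disc of radius greater than $e^{-\omega}$. Let $p_{i}$ be the greatest common divisor of the lengths in $\cR_{i}$. By (1), the zeros of $1-\cR_{i}(z)$ in $|z|\le e^{-\omega}$ are the solutions of $(e^{\omega}z)^{p_{i}}=1$, and they are simple. Subtracting the principal parts gives the asymptotic formula. Proposition \ref{prop:pure} gives $c_{n}\ge1$.
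\end{proof}

Let $\Gamma_{i}$ be the set of concatenations of words in $\cR_{i}$. These concatenations are normal forms, and they are both forward and backward.

\section{Patterns and gates}\label{section:pattern}

\subsection{Frequency of patterns}

An element $\pi\in G$ is a \emph{$K$-pattern} if it is represented by a word $v$ such that $v$ and $v^{-1}$ are $K$-escaping. For instance, all elements of the sets $\Gamma_{i}$ are $K$-patterns for one value of $K$. Arbitrary elements can be padded to become patterns. Fix a loxodromic $\varphi$ of $Y$, so that $\|\varphi^{k}\|=k\tau_{0}+O(1)$ for some $\tau_{0}>0$.

\begin{lem}\label{lem:pad}
For each $\eta>0$ there exists $K$ such that $\varphi^{k}*(u*\varphi^{k})$ is a $K$-pattern for all $u\in G$ and all $k\ge\eta|u|$.
\end{lem}

\begin{proof}
Write the element as $\pi=\varphi^{k}fuf'\varphi^{k}$ with $f,f'\in F$, and spell it using the normal forms of $\varphi,f,u,f'$. This word has at most $C_{\eta}(k+1)$ letters, and $\|\pi\|\ge2k\tau_{0}+\|u\|-C$. Prefixes of the first $\varphi^{k}$ satisfy the required inequality. By Lemma \ref{lem:backtrack} with $v=\eta\tau_{0}/2$, every suffix of $fuf'\varphi^{k}$ has norm at most $\frac32k\tau_{0}+\|u\|+C_{\eta}$. So all the remaining prefixes have norm at least $\frac12k\tau_{0}-C_{\eta}$. The argument for the inverse word is the same.
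\end{proof}

Given $r>0$, we say that $\pi$ \emph{$r$-occurs} in $g\in\Sigma_{n}$ at position $s$ if $g[s,s+|\pi|]\in B_{r}\pi B_{r}$. In this case,
\begin{equation}\label{eqn:occur}
g=a\pi b\quad\textrm{for some }a\in B_{s+r}\textrm{ and }b\in B_{n-s-|\pi|+r}.
\end{equation}
The point of the next proposition is that $r$ and $c$ do not depend on the pattern.

\begin{prop}\label{prop:Gibbs}
For each $K$ there exist $r,c>0$ with the following property. For each $K$-pattern $\pi$ and each $E\subseteq\Sigma_{n}$, writing $\delta:=e^{-\omega n}\#E$, we have
\[
\#\{(g,s):\textrm{$g\in E$ and $\pi$ $r$-occurs in $g$ at $s$}\}\ge\big(c\delta^{2}-o(1)\big)\,ne^{\omega(n-|\pi|)}.
\]
Here $o(1)\to0$ as $n\to\infty$, at a rate that depends on $\pi$ but not on $E$.
\end{prop}

\begin{proof}
In this proof, the constants $c$ and $C$ depend on $K$ but not on $\pi$. Let $\Omega$ be the set of pairs $(a,b)$ obtained by cutting a word $ab\in E$ at a cut point. By Lemma \ref{lem:massGap},
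\[
(c\delta-o(1))\,ne^{\omega n}\le\#\Omega\le Cne^{\omega n}.
\]
For $(a,b)\in\Omega$, define
\[
\Phi(a,b):=a*(\pi*b)=af\pi f'b\in B_{n+|\pi|+C}.
\]
Let $\gamma(a,b)$ be the path spelled by the normal forms of $a,f,\pi,f',b$.

\emph{Step 1: the paths $\gamma(a,b)$ are almost geodesic.} Let $v$ be a word witnessing that $\pi$ is a $K$-pattern. We have $\|\Phi(a,b)\|\ge\|a\|+\|\pi\|+\|b\|-C$. So Lemma \ref{lem:track} applies to the pairs $(af,v)$ and $(v,f'b)$. By its part (1), the words $(afv)^{-1}$ and $vf'b$ are $C$-escaping. So the lemma also applies to the pairs $(af,vf'b)$ and $(afv,f'b)$. By its part (2),
\[
|\Phi(a,b)|\ge|af|+|\pi f'b|-C\ge|a|+|\pi|+|b|-C.
\]
Thus the length of $\gamma(a,b)$ is at most $|\Phi(a,b)|+C$. In particular, its vertex at time $t$ has word length $t+O(1)$.

\emph{Step 2: collisions produce occurrences.} Suppose that $\Phi(a,b)=\Phi(a_{1},b_{1})=a_{1}f_{1}\pi f_{1}'b_{1}$. By Step 1 and Lemma \ref{lem:track}(2), the path $\gamma(a,b)$ passes within $C$ of $a_{1}f_{1}$ and of $a_{1}f_{1}\pi$. These two elements have word lengths $|a_{1}|+O(1)$ and $|a_{1}|+|\pi|+O(1)$. Hence they are within a uniform distance $r$ of the vertices of $\gamma(a,b)$ at times $|a_{1}|$ and $|a_{1}|+|\pi|$, respectively. There are two consequences.
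\begin{itemize}
\item[(i)] Given $(a,b)$ and $|a_{1}|$, there are at most $C$ choices of $(a_{1},b_{1})$.
\item[(ii)] If $|a_{1}|\ge|a|+|\pi|+2\max_{f\in F}|f|$, then both vertices lie on the part of $\gamma(a,b)$ that spells $b$. So $\pi$ $r$-occurs in $ab$ at the position $s=|a_{1}|-|\pi|-|f|-|f'|$.
\end{itemize}

\emph{Step 3: counting.} By the Cauchy--Schwarz inequality, the number of ordered pairs of elements of $\Omega$ with the same image under $\Phi$ is at least
\[
(\#\Omega)^{2}/\#B_{n+|\pi|+C}\ge(c\delta^{2}-o(1))\,n^{2}e^{\omega(n-|\pi|)}.
\]
By (i), at most $C(|\pi|+1)\#\Omega=o(n^{2})e^{\omega(n-|\pi|)}$ of these pairs satisfy the hypothesis of (ii) in neither order. Half of the remaining pairs satisfy it in the given order, and each of those produces an occurrence $(ab,s)$. This occurrence together with $|a|$ determines $(a,b)$ and $|a_{1}|$. By (i), each occurrence is therefore produced at most $C(n+1)$ times.
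\end{proof}

\subsection{Gates are generic}

We now return to the action on $X$.

\begin{prop}\label{prop:gate}
For each $\ell$ there exists $K$ such that, for all $n$ and all $x,y\in X$, the following holds outside a set of $\Prob_{n}$-probability $Ke^{-n/K}$. We have $d(x,gy)\ge\ell$, and $g[0,t]o$ is a $K$-gate between $x$ and $gy$ for some $t$.
\end{prop}

\begin{proof}
\emph{Step 1: a single block.} Let $M$ be large. Apply Lemma \ref{lem:Schottky} with $(\#F)^{2}M$ elements, and pad all of them by Lemma \ref{lem:pad} with $\eta=1$ and the same $k$. At least $M$ of them use the same pair $f,f'$. We thus obtain $u_{1},\ldots,u_{M}$ and $X_{1},\ldots,X_{M}$ as in Lemma \ref{lem:Schottky}, and $\alpha,\beta\in G$, such that each $\pi_{i}:=\alpha u_{i}\beta$ is a $K_{1}$-pattern. Here $K_{1}$ does not depend on $M$. Neither do the constants $r,c$ of Proposition \ref{prop:Gibbs}, nor the constants $C_{1},C_{2}$ below.

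Let $g\in\Sigma_{m}$. Give each $r$-occurrence $(i,s)$ of $\pi_{i}$ in $g$ the weight $e^{\omega|\pi_{i}|}/m$, and let $\Xi(g)$ be the total weight. Let $E:=\{\Xi\le\sqrt M\}$ and $\delta:=e^{-\omega m}\#E$. Summing Proposition \ref{prop:Gibbs} over $i$ gives $\sqrt M\delta\ge M(c\delta^{2}-o(1))$. So we can fix $m$ such that $\Prob_{m}(E)\le\delta\le2/(c\sqrt M)$.

Using \eqref{eqn:occur}, fix for each occurrence a factorization
\[
g=au_{i}b,\qquad a\in B_{s+r}\alpha,\quad b\in\beta B_{m-s-|\pi_{i}|+r}.
\]
Let $\Xi_{x}^{-}(g)$ be the total weight of the occurrences with $a^{-1}x\in X_{i}$. Let $\Xi_{y}^{+}(g)$ be the total weight of those with $by\in X_{i}$. Given $s$ and $a$, at most one index $i$ satisfies $a^{-1}x\in X_{i}$. Counting first $a$ and then $b$ with Proposition \ref{prop:pure}, we find that $\Xi_{x}^{-}$ has mean at most $C_{1}$ under $\Prob_{m}$. By symmetry, so does $\Xi_{y}^{+}$.

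Call $g$ \emph{left-bad for $x$} if $g\in E$ or $\Xi_{x}^{-}(g)\ge\sqrt M/2$. Call it \emph{right-bad for $y$} if $\Xi_{y}^{+}(g)\ge\sqrt M/2$. For all $x$ and $y$, each of these events has probability at most $\eta:=C_{2}/\sqrt M$. If neither holds, some occurrence has $a^{-1}x\notin X_{i}$ and $by\notin X_{i}$. Then $d(x,gy)\ge\ell$, and $ao$ is a gate between $x$ and $gy$. Since $|a|\le m+r+|\alpha|$, the point $o$ is a $K$-gate as well, for a constant $K$ that does not depend on $x$, $y$ or $g$. We choose $M$ such that $2C_{0}\sqrt\eta\le1/2$.

\emph{Step 2: many blocks.} Cut $g\in\Sigma_{n}$ into $k=\lfloor n/m\rfloor$ blocks $h_{1},\ldots,h_{k}$ of length $m$ and a remainder $h_{k+1}$. Let $\mathsf{L}_{j}$ be the event that $h_{j}$ is left-bad for $(h_{1}\cdots h_{j-1})^{-1}x$. Let $\mathsf{R}_{j}$ be the event that $h_{j}$ is right-bad for $h_{j+1}\cdots h_{k+1}y$. If neither holds for some $j$, then the conclusion holds with $t=(j-1)m$.

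Otherwise, events of one of the two kinds hold for at least $k/2$ indices. Under the product measure, revealing the blocks from left to right gives $\Prob(\bigcap_{j\in J}\mathsf{L}_{j})\le\eta^{\#J}$. Revealing them from right to left gives the same bound for the $\mathsf{R}_{j}$. By Corollary \ref{cor:product}, the exceptional probability is at most $C_{0}^{k+1}\cdot2\cdot2^{k}\eta^{k/2}\le2C_{0}2^{-k}$.
\end{proof}

The left/right splitting in Step 2 is modelled on the Haagerup--Pisier bound for sums of free generators \cite{HP93}.

\begin{cor}\label{cor:gate}
There exists $K$ such that the following hold.
\begin{enumerate}
\item Cut $g\in\Sigma_{n}$ as $g_{1}g_{2}g_{3}$ with prescribed lengths and $|g_{2}|=k$. Let $x,y\in X$ be functions of $(g_{1},g_{3})$. Outside a set of $\Prob_{n}$-probability $Ke^{-k/K}$, there is a $K$-gate between $x$ and $g_{1}g_{2}y$ within $Lk$ of $g_{1}o$.
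\item $\Prob_{n}\big((x,go)_{o}>t\big)\le Ke^{-t/K}$ for all $n$, $t$ and $x\in X$.
\end{enumerate}
\end{cor}

\begin{proof}
Item (1) follows from Proposition \ref{prop:gate} and Corollary \ref{cor:product}. For $k\le n$, apply it with $g_{1}$ empty and $y=g_{3}o$. This gives $(x,go)_{o}\le Lk+K$ outside probability $Ke^{-k/K}$. For $k>n$ this inequality always holds. Item (2) follows.
\end{proof}

\section{Limit laws}\label{section:limit}

\subsection{Reduction to random walks}\label{subsection:reduce}

Fix an index $i$ of Theorem \ref{thm:renewal}. The formula $\mu_{i}(r):=e^{-\omega|r|}$ defines a probability measure on $\cR_{i}$ with a finite exponential moment. Let $r_{1},r_{2},\ldots$ be i.i.d. with law $\mu_{i}$, and let $Z_{k}:=r_{1}\cdots r_{k}$. Let $W=W^{(i)}$ be the infinite word $r_{1}r_{2}\cdots$, and put $\ell_{i}:=\E|r_{1}|$.

The integers $|Z_{k}|=|r_{1}|+\cdots+|r_{k}|$ are the \emph{renewal times}. By unique factorization, the probability that $n$ is a renewal time is
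\[
\rho_{i}(n)=e^{-\omega n}\#(\Gamma_{i}\cap\Sigma_{n}),
\]
and conditionally on this event $W[0,n]$ is uniform on $\Gamma_{i}\cap\Sigma_{n}$. By the renewal theorem, $\rho_{i}(n)\to p_{i}/\ell_{i}$ along the multiples of $p_{i}$. The gap between a time $s$ and the next renewal time exceeds $t$ with probability at most $\sum_{j>t}\Prob(|r_{1}|\ge j)$. So these gaps are tight, uniformly in $s$.

By Kingman's theorem, $D(Z_{k})/|Z_{k}|$ converges almost surely to a constant $\lambda_{i}\le L$. It follows that $D(W[0,n])/n\to\lambda_{i}$ almost surely. Put $Q_{i}(g):=D(g)-\lambda_{i}|g|$.

We use the following result of Mathieu and Sisto.

\begin{thm}[{\cite[Theorems 4.1 and 4.2]{MS20}}]\label{thm:MS}
Let $(r_{j})$ be i.i.d., and let $q_{k}=q_{k}(r_{1},\ldots,r_{k})$ be real random variables with $\E q_{1}^{2}<\infty$. Suppose that the defects $q_{k+l}-q_{k}-q_{l}(r_{k+1},\ldots,r_{k+l})$ are bounded in $L^{2}$, uniformly in $k$ and $l$. Then $\E q_{k}/k$ and $\operatorname{Var}(q_{k})/k$ have limits $\ell$ and $s^{2}$, and $(q_{k}-\ell k)/\sqrt k$ converges in law to $\mathcal{N}(0,s^{2})$.
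\end{thm}

\begin{lem}\label{lem:component}
We have $\lambda_{i}>0$. Moreover, there exists $\sigma_{i}\ge0$ such that $Q_{i}(g)/\sqrt n$ converges in law to $\mathcal{N}(0,\sigma_{i}^{2})$ in each of the following cases:
\begin{enumerate}
\item $g=W[0,n]$;
\item $g$ is uniform on $\Gamma_{i}\cap\Sigma_{n}$, and $n\to\infty$ along the multiples of $p_{i}$.
\end{enumerate}
\end{lem}

\begin{proof}
We have $\Prob(Z_{k}=g)\le e^{-\omega|g|}$ and $|Z_{k}|\ge k$. Summing over the spheres of radius at least $k$, we see that the conclusion of Proposition \ref{prop:gate} holds for $g=Z_{k}$ outside probability $Ke^{-k/K}$. For $l\ge k$, apply this with $y=Z_{k}^{-1}Z_{l}o$, which is independent of $Z_{k}$. We get $(x,Z_{l}o)_{o}\le L|Z_{k}|+K$ outside probability $Ke^{-k/K}$. For $l<k$ this inequality always holds. Since $\Prob(|Z_{k}|>Ck)\le e^{-k}$ for large $C$, we conclude that
\begin{equation}\label{eqn:deviation}
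\Prob\big((x,Z_{l}o)_{o}>t\big)\le Ke^{-t/K}\qquad\textrm{for all $x\in X$, $l$ and $t$}.
\end{equation}

In particular, $\E D(Z_{k+l})\ge\E D(Z_{k})+\E D(Z_{l})-C$, and hence $\lambda_{i}\ell_{i}\ge(\E D(Z_{k})-C)/k$ for each $k$. Since $\ell$ is arbitrary in Proposition \ref{prop:gate}, $D(Z_{k})\to\infty$ in probability. So $\lambda_{i}>0$.

The defects of $q_{k}:=Q_{i}(Z_{k})$ are $-2(Z_{k}^{-1}o,Z_{k}^{-1}Z_{k+l}o)_{o}$. By \eqref{eqn:deviation}, Theorem \ref{thm:MS} applies, and $\E q_{k}/k\to0$. Write the limiting variance as $\ell_{i}\sigma_{i}^{2}$.

(1) Let $k=\lfloor n/\ell_{i}-t\sqrt n\rfloor$. If $t$ is a large constant, then with probability close to $1$ we have $0\le n-|Z_{k}|\le C_{t}\sqrt n$. On this event $W[0,n]=Z_{k}V$, where $V$ is a prefix of $r_{k+1}r_{k+2}\cdots$ of length at most $C_{t}\sqrt n$, and
\[
Q_{i}(W[0,n])=Q_{i}(Z_{k})+Q_{i}(V)-2(Z_{k}^{-1}o,Vo)_{o}.
\]
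By the law of large numbers above, $Q_{i}$ is $o(\sqrt n)$ in probability, simultaneously for all such prefixes. By \eqref{eqn:deviation}, the exponential moment and a union bound, the Gromov product is $O(\log n)$ in probability, again for all such prefixes. This proves (1).

(2) Let $n'=n-\lfloor n^{1/3}\rfloor$, and let $n''$ be the first renewal time that is at least $n'$. Given $W[0,n'']$, the probability that $n$ is a renewal time is $\rho_{i}(n-n'')$. This tends to $p_{i}/\ell_{i}$ in probability. So conditioning on $n$ being a renewal time changes the law of $W[0,n']$ by $o(1)$ in total variation. Since $Q_{i}(W[0,n])-Q_{i}(W[0,n'])=O(n^{1/3})$, item (2) follows from (1).
\end{proof}

\begin{lem}\label{lem:compare}
The constants $\lambda_{i}$ and $\sigma_{i}$ do not depend on $i$.
\end{lem}

\begin{proof}
Fix indices $i,j$, an open interval $I\subseteq\mathbb{R}$ and a multiple $m$ of $p_{i}$. Let
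\[
\Pi:=\{\pi\in\Gamma_{i}\cap\Sigma_{m}:Q_{i}(\pi)/\sqrt m\in I\}.
\]
Apply Proposition \ref{prop:Gibbs} to each $\pi\in\Pi$ and to $E=\Gamma_{j}\cap\Sigma_{n}$, where $n$ is a large multiple of $p_{j}$. At most $(\#B_{r})^{2}$ elements of $\Pi$ can $r$-occur at a given position of a given word. Each element of $E$ is a prefix of $W^{(j)}$ with probability at least $e^{-\omega n}$. Summing over $\Pi$ and letting $n\to\infty$, we obtain
\[
e^{-\omega m}\#\Pi\le C\sup_{s}\Prob\big(W^{(j)}[s,s+m]\in B_{r}\Pi B_{r}\big),
\]
where $C$ and $r$ do not depend on $m$ or $I$.

The $m$ letters of $W^{(j)}$ that follow the first renewal time after $s$ have the law of $W^{(j)}[0,m]$. They differ from $W^{(j)}[s,s+m]$ by left and right multiplication by elements whose lengths are tight, uniformly in $s$ and $m$. Let $\xi$ be a standard Gaussian, and let $I^{+}$ be the closed $1$-neighborhood of $I$. Letting $m\to\infty$ and using Lemma \ref{lem:component}(2) on the left, we get
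\[
\Prob(\sigma_{i}\xi\in I)\le C\limsup_{m\to\infty}\Prob\Big(\frac{D(W^{(j)}[0,m])-\lambda_{i}m}{\sqrt m}\in I^{+}\Big).
\]
Taking $I=(-1,1)$ forces $\lambda_{i}=\lambda_{j}$. Taking $I=(t,\infty)$ and using Lemma \ref{lem:component}(1) then gives $\Prob(\sigma_{i}\xi>t)\le C\Prob(\sigma_{j}\xi\ge t-1)$ for all $t$. Hence $\sigma_{i}\le\sigma_{j}$, and equality follows by symmetry.
\end{proof}

We denote the common values by $\lambda$ and $\sigma$, and put $Q(g):=D(g)-\lambda|g|$.

Under $\Prob_{n}$, the probability of $\cZ$ tends to $0$. Outside $\cZ$, write $g=a\gamma b$ with $a\in\cA_{i}$, $\gamma\in\Gamma_{i}$ and $b\in\cB_{i}$. Each triple $(i,a,b)$ has probability at most $e^{-\omega(|a|+|b|)}$, so $|a|+|b|$ is tight. Given this triple, $\gamma$ is uniform on $\Gamma_{i}\cap\Sigma_{n-|a|-|b|}$. Lemmata \ref{lem:component} and \ref{lem:compare} therefore give
\begin{equation}\label{eqn:CLT}
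Q(g)/\sqrt n\longrightarrow\mathcal{N}(0,\sigma^{2})\quad\textrm{in law under $\Prob_{n}$}.
\end{equation}

\subsection{Exponential bounds and quasi-isometric embedding}

\begin{lem}\label{lem:LD}
For each $\epsilon>0$ there exists $K$ such that $\Prob_{n}(|Q(g)|>\epsilon n)\le Ke^{-n/K}$ for all $n$.
\end{lem}

\begin{proof}
Choose $\eta>0$ with $2C_{0}\eta^{\epsilon}\le1/2$. By \eqref{eqn:CLT} and Corollary \ref{cor:gate}(2), there exists $m$ such that for each $x\in X$,
\[
\Prob_{m}\big(|Q(h)|\le\epsilon m\textrm{ and }(x,ho)_{o}\le\epsilon m\big)\ge1-\eta.
\]
Cut $g$ into $k=\lfloor n/m\rfloor$ blocks $h_{j}$ of length $m$ and a remainder. The increment
\[
D(h_{1}\cdots h_{j})-D(h_{1}\cdots h_{j-1})=D(h_{j})-2\big((h_{1}\cdots h_{j-1})^{-1}o,h_{j}o\big)_{o}
\]
is always within $2Lm$ of $\lambda m$. Under the product measure, given the previous blocks, it is within $3\epsilon m$ of $\lambda m$ with probability at least $1-\eta$. By Corollary \ref{cor:product}, the probability that this fails for more than $\epsilon k$ blocks is at most $C_{0}^{k+1}2^{k}\eta^{\epsilon k}\le C_{0}2^{-k}$. Outside this event, $|Q(g)|\le(3+2L)\epsilon n+2Lm$. As $\epsilon$ is arbitrary, the lemma follows.
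\end{proof}

\begin{lem}\label{lem:self}
There exists $K$ such that the following hold for all $n$ and $t$.
\begin{enumerate}
\item Outside a set of $\Prob_{n}$-probability $Ke^{-n/K}$, a geodesic $[o,go]$ contains a $K$-gate between its endpoints at distance at least $\lambda n/4$ from both of them.
\item $\Prob_{n}\big((go,g^{-1}o)_{o}>t\big)\le Ke^{-t/K}$.
\end{enumerate}
\end{lem}

\begin{proof}
We may assume that $n$ is large. Cut $g$ as $g'g''$ with $|g'|=\lfloor n/2\rfloor$. By Lemma \ref{lem:LD} and Corollary \ref{cor:product}, we may assume that $D(g)$, $2D(g')$ and $2D(g'')$ are within $\lambda n/20$ of $\lambda n$. Let $k_{0}:=\lfloor\lambda n/(10L)\rfloor$.

Apply Corollary \ref{cor:gate}(1) to the first $k_{0}$ letters of $g''$. Outside exponentially small probability, there is a $K$-gate between $o$ and $go$ within $\lambda n/10$ of $g'o$. Moving it by at most $K$ onto $[o,go]$ proves (1).

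For $k\le k_{0}$, apply Corollary \ref{cor:gate}(1) to the first $k$ letters of $g'$. Outside probability $Ke^{-k/K}$, there is a $K$-gate $p$ between $g''^{-1}o$ and $g'o$ with $d(o,p)\le Lk$. We have
\[
(g'o,go)_{o}=\tfrac12\big(D(g)+D(g')-D(g'')\big)\ge0.45\lambda n,
\]
and likewise $(g''^{-1}o,g^{-1}o)_{o}\ge0.45\lambda n$. So the first and the last geodesic of the path $g''^{-1}o\to g^{-1}o\to go\to g'o$ miss $B_{X}(p,K)$. The middle one must meet it, whence $(go,g^{-1}o)_{o}\le Lk+K$. Since this Gromov product never exceeds $Ln$, item (2) follows after enlarging $K$.
\end{proof}

The measure $\nu_{n}$ is a mixture of the measures $\Prob_{m}$, $m\le n$, with weights at most $C_{0}e^{-\omega(n-m)}$. Hence Corollary \ref{cor:gate}(2), the limit \eqref{eqn:CLT}, and Lemmata \ref{lem:LD} and \ref{lem:self} pass to balls, with $D(g)-\lambda n$ in place of $Q(g)$ and $\lambda n/5$ in place of $\lambda n/4$.

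\begin{proof}[Proof of Theorem \ref{thm:qi}]
We may assume that $n$ is large. Put $t:=\epsilon n/10$. Let $g_{1},\ldots,g_{k}$ be independent with law $\nu_{n}$. Their inverses have the same law. Outside probability $Kk^{2}e^{-n/K}$, the following hold:
\begin{itemize}
\item $|D(g_{i})-\lambda n|\le t$ for each $i$, by Lemma \ref{lem:LD};
\item $(ho,h'o)_{o}\le t$ for all distinct letters $h,h'$, by Lemma \ref{lem:self}(2) and Corollary \ref{cor:gate}(2);
\item each $[o,g_{i}o]$ contains a gate at distance at least $\lambda n/5$ from its endpoints, with a uniform gate constant $C$, by Lemma \ref{lem:self}(1).
\end{itemize}
Since $t\le\lambda n/10$, Lemma \ref{lem:pingpong} applies. It shows that $H$ is free with contracting orbit, and that $D(w)\ge(\lambda n-3t-2C)m\ge(\lambda-\epsilon)nm$. The upper bound is the triangle inequality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:expBd}]
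The first estimate is Theorem \ref{thm:qi} for $k=1$, applied to the words $g^{m}$. For $t\le\lambda n/10$, Lemmata \ref{lem:self} and \ref{lem:pingpong} give $\tau(g)\ge D(g)-2t-2C$ outside probability $Ke^{-t/K}$. Since $D(g)-\tau(g)\le Ln$ on $B_{n}$, the second estimate follows for all $t$ after enlarging $K$.
\end{proof}

\subsection{CLT and non-degeneracy}

\begin{proof}[Proof of Theorem \ref{thm:CLT}]
The CLT for displacement is \eqref{eqn:CLT}. By Theorem \ref{thm:expBd}, $D(g)-\tau(g)$ is tight, so the CLT for translation length follows. It remains to show that if $\sigma=0$, then the orbit map is a quasi-isometric embedding.

Fix an index $i$, and let $s_{k}$ be the standard deviation of $Q(Z_{k})$. By \eqref{eqn:deviation}, we have $s_{2k}\ge\sqrt2s_{k}-C$. If some $s_{k}$ exceeded $C/(\sqrt2-1)$, then $s_{2^{j}k}^{2}/2^{j}$ would be bounded away from $0$, contrary to $\sigma=0$. So $s_{k}$ is bounded. The means $\E Q(Z_{k})$ are additive up to a bounded error and are $o(k)$, so they are bounded too. Thus the variables $Q(Z_{k})$ are tight.

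We have $|Q(a\gamma b)-Q(\gamma)|\le2L(|a|+|b|)$, and an element of $\Gamma_{i}\cap B_{n}$ has at most $n$ factors. Theorem \ref{thm:renewal} and dominated convergence therefore give a function $\eta(t)$, tending to $0$ as $t\to\infty$, such that
\begin{equation}\label{eqn:tight}
\sum_{g\in B_{n},\ |Q(g)|>t}e^{-\omega|g|}\le\eta(t)(n+1)\qquad\textrm{for all $n$}.
\end{equation}
Fix $t$ with $\eta(t)<1/4$. Then $E_{n}:=\{g\in\Sigma_{n}:|Q(g)|\le t\}$ has at least $e^{\omega n}/2$ elements for infinitely many $n$.

Let $\pi$ be a $K$-pattern. For large such $n$, Proposition \ref{prop:Gibbs} gives at least $\frac c5ne^{\omega(n-|\pi|)}$ triples $(s,a,b)$ as in \eqref{eqn:occur} with $a\pi b\in E_{n}$. By \eqref{eqn:tight} and Proposition \ref{prop:pure}, at most $C\eta(t')ne^{\omega(n-|\pi|)}$ of them have $|Q(a)|>t'$ or $|Q(b)|>t'$. Here $c$ and $C$ depend only on $K$. So, for some $t'=t'(K)$, there is a triple with $|Q(a)|\le t'$ and $|Q(b)|\le t'$. Since $|a|+|\pi|+|b|\le n+2r$, we get
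\[
-t\le Q(a\pi b)\le Q(a)+Q(\pi)+Q(b)+2\lambda r.
\]
Hence $Q$ is bounded below on the set of $K$-patterns, for each $K$.

Finally, let $\eta>0$ and $u\in G$, and apply this to the pattern of Lemma \ref{lem:pad} with $k=\lceil\eta|u|\rceil$. We obtain $Q(u)\ge-4L|\varphi|\eta|u|-C_{\eta}$. For small $\eta$, this gives $D(u)\ge\frac12\lambda|u|-C$ for all $u\in G$, as desired.
\end{proof}

\end{document}
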